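\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Dimension of harmonic measures]{Exact dimension and dimension drop for harmonic measures on the boundary of Teichm\"uller space}
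\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the harmonic measure of a non-elementary random walk on the mapping class group of a closed surface of genus $\mathsf g\ge 2$. Assuming only a finite first moment in the Teichm\"uller metric, we prove that this measure is exact dimensional on the Thurston boundary and that its dimension obeys a Ledrappier--Young formula. The dimension is full if and only if the entropy is $6\mathsf g-6$ times the escape rate, and this happens if and only if the measure is absolutely continuous. In particular, the harmonic measure of every finitely supported walk has dimension strictly less than $6\mathsf g-7$. The proofs rest on a linearization: along suitable random times, the walk acts on a piece of the boundary as a product of i.i.d.\ matrices.

\noindent{\bf MSC classes:} 30F60, 60G50, 37C45, 28A80
\end{abstract}

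\maketitle

\section{Introduction}

Throughout, $\Sigma$ is a closed oriented surface of genus $\mathsf g\ge2$ and $G$ is its mapping class group. We write $(X,d)$ for Teichm\"uller space with the Teichm\"uller metric, pick a basepoint $o\in X$, and set $D=6\mathsf g-6$. The Thurston boundary $\PMF$ of $X$ is a piecewise linear sphere of dimension $D-1$. Its charts determine a bi-Lipschitz class of metrics and a Lebesgue measure class. The letter $\mu$ stands for a \emph{non-elementary} probability measure on $G$, and $\omega_n=g_1\cdots g_n$ is the random walk that it drives (see Subsection \ref{sub:rw}).

Kaimanovich and Masur proved in \cite{KM96} that $\omega_no$ converges almost surely to a point $\xi\in\PMF$. The law $\nu$ of $\xi$ is the \emph{harmonic measure}. We say that $\mu$ has \emph{finite first moment} if $\E\, d(o,g_1o)<\infty$. In this case the walk has a finite escape rate and a finite asymptotic entropy,
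\[
\lambda=\lim_n \frac1n\,\E\, d(o,\omega_no),\qquad h=\lim_n\frac1n H(\omega_n).
\]
The way the walk approaches $\xi$ is well understood. For instance, Choi \cite{Cho21} established geodesic tracking and showed that the central limit theorem requires exactly a second moment. Our subject is the size of the set in which $\xi$ lands. The measure $\nu$ is \emph{exact dimensional} if there is a number $\dim\nu$ such that
\[
\lim_{r\to0}\frac{\log\nu(B(x,r))}{\log r}=\dim\nu\qquad\text{for $\nu$-almost every }x .
\]
Then $\dim\nu$ is also the least Hausdorff dimension of a set of full measure.

For proper actions on hyperbolic spaces, harmonic measures are exact dimensional and the dimension is entropy divided by escape rate (Ledrappier \cite{Led83}, Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM11}, Tanaka \cite{Tan19}). These results use the conformality of the boundary action. For linear groups acting on projective spaces and flag varieties, exact dimensionality is due to Hochman and Solomyak \cite{HS17}, Rapaport \cite{Rap21}, and Ledrappier and Lessa \cite{LL23}. These results use linearity, as does the parallel theory of self-affine measures \cite{BK17}, \cite{Fen23}.

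The action of $G$ on $\PMF$ is neither conformal nor linear, and it is not even differentiable. Earlier work on the size of $\nu$ concerns its measure class. Gadre \cite{Gad14} proved that $\nu$ is singular when $\mu$ has finite support, and Gadre, Maher and Tiozzo \cite{GMT17} treated measures with finite first moment in a word metric. In the other direction, Eskin and Rafi \cite{ER26} obtain absolutely continuous harmonic measures from walks with an exponential Teichm\"uller moment. Singularity does not bound the dimension, and to our knowledge neither exact dimensionality nor a drop in dimension was known for simple random walks on $G$. Our first result settles the former.

\begin{theorem}[Exact dimensionality]\label{thm:exact}
If $\mu$ has finite first moment, then $\nu$ is exact dimensional and
\[
\frac{h}{2\lambda}\ \le\ \dim\nu\ \le\ \frac{h}{2\lambda}+3\mathsf g-4 .
\]
\end{theorem}

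We also obtain a formula of Ledrappier--Young type (Theorem \ref{thm:LY}). The entropy splits among finitely many contraction rates, and each rate contributes its share of the entropy divided by the rate. The next theorem says exactly when the dimension is full.

\begin{theorem}[Full dimension]\label{thm:full}
If $\mu$ has finite first moment, then $h\le(6\mathsf g-6)\lambda$ and the following are equivalent:
\begin{enumerate}
\item $\dim\nu=6\mathsf g-7$;
\item $h=(6\mathsf g-6)\lambda$;
\item $\nu$ is absolutely continuous with respect to Lebesgue measure;
\item $\nu$ is not singular with respect to Lebesgue measure.
\end{enumerate}
\end{theorem}

The inequality is Guivarc'h's fundamental inequality, and the new content is the equality case. For its counterparts in negative curvature, proved under stronger moment conditions, see \cite{BHM11} and \cite{GMM18}. Theorem \ref{thm:full} turns each singularity theorem into a statement about dimension.

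\begin{corollary}[Dimension drop]\label{cor:drop}
Suppose that $\mu$ is finitely supported, or that $\mu$ has finite first moment in a word metric and the semigroup generated by its support is a group. Then $h<(6\mathsf g-6)\lambda$, and $\nu$ is carried by a set of Hausdorff dimension strictly less than $6\mathsf g-7$.
\end{corollary}

By \cite{ER26}, the word metric cannot be replaced here with the Teichm\"uller metric.

These results come from the following structure theorem. It needs no moment condition and no assumption on the strata that the walk visits.

\begin{theorem}[Linearization]\label{thm:linear}
There exist a compact set $U\subseteq\PMF$ with nonempty interior, a bi-Lipschitz embedding of $U$ into a finite-dimensional projective space $\mathrm P(V)$, an event $E$ of positive probability, and random times $0=\tau_0<\tau_1<\cdots$ with the following properties. Conditioned on $E$:
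\begin{enumerate}
\item the pairs $(\tau_k-\tau_{k-1},\ \gamma_k:=\omega_{\tau_{k-1}}^{-1}\omega_{\tau_k})$ are i.i.d., and $\tau_1$ has finite mean;
\item each $\gamma_k$ maps $U$ into itself and acts there as a linear map of $V$;
\item $\bigcap_n\gamma_1\cdots\gamma_nU=\{\xi\}$.
\end{enumerate}
\end{theorem}

Let us describe the ideas and their origins. It is classical that a mapping class acts linearly on the weights of an invariant train track. We replace train tracks with the intersection number, which has finite rank as a kernel near the two fixed points of any pseudo-Anosov class. Every mapping class that nests a pair of neighborhoods of these points therefore acts linearly on one fixed space of functions. We then cut the walk into independent pieces of this kind. The cutting times play the role of the pivotal times in \cite{Gou22} and \cite{Cho21}. Their construction follows the regeneration scheme of Sznitman and Zerner \cite{SZ99}, a version of which was used for surface groups in \cite{HMM18}.

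The resulting matrices are countably many, have only a first moment, may have overlapping images, and need not be invertible. We therefore prove the dimension formula directly. As in \cite{LY85}, \cite{Fen23} and \cite{Rap21}, we condition along the Oseledets filtration. In place of the density theorems used there, we use an inequality of Barron \cite{Bar85}, by which the usual entropy inequalities hold pathwise up to a sublinear error. Finally, for Theorem \ref{thm:full} we compare the position of the walk at a uniformly chosen time with a Poincar\'e series. The extra entropy of the random time cancels a logarithmic error, which is why a first moment suffices.

Section \ref{sec:prelim} collects the background. We linearize the nesting mapping classes in Section \ref{sec:linear} and prove Theorem \ref{thm:linear} in Section \ref{sec:renewal}. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}, and Theorem \ref{thm:full} and Corollary \ref{cor:drop} in Section \ref{sec:ac}.

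\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ for a deterministic constant $C$ that depends only on the data fixed so far. We write $a\asymp b$ if $a\lesssim b\lesssim a$.

\subsection{Measured foliations}

We refer to \cite{FLP79}, \cite{PH92} and \cite{Iva92} for this material. Let $\MF$ be the space of measured foliations, including $0$, and let $i$ be the intersection number. There are simple closed curves $c_1,\dots,c_r$ such that $x\mapsto(i(x,c_k))_k$ is a piecewise linear embedding of $\MF$ in $\R^r$. We put
\[
\rho(x,x')=\max_k|i(x,c_k)-i(x',c_k)|,\qquad |x|=\rho(x,0),
\]
and identify $\PMF$ with $\{|x|=1\}$. The metric $\rho$ is locally bi-Lipschitz to the Euclidean metric of the charts. The notation $gx$ refers to the action on $\MF$. Images of subsets of $\PMF$, images of measures, and limits in $\PMF$ are understood projectively. For $g\in G$ we set $\|g\|=\|g^{-1}\|=e^{d(o,go)}$.

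For $A\subseteq\PMF$, let $\Leb(A)$ be the Thurston measure of $\{tx:x\in A,\ 0<t\le1\}$. Let $\UE\subseteq\PMF$ be the set of minimal uniquely ergodic foliations. If $\xi\in\UE$, then $i(\xi,y)=0$ only when $y$ is a multiple of $\xi$.

\begin{fact}\label{fact:basic}
The following hold.
\begin{enumerate}
\item \emph{(\cite{Ree81}, \cite{LS04})} $|i(x,y)-i(x',y)|\lesssim|y|\,\rho(x,x')$ for all $x,x',y\in\MF$.
\item \emph{(\cite{Ker80})} $\sup_{|x|=1}|gx|\asymp\|g\|$ for all $g\in G$.
\item $\Leb(B(x,r))\asymp r^{D-1}$ for $r\le1$, and $\Leb(gA)=\int_A|gx|^{-D}\,d\Leb(x)$.
\item A pseudo-Anosov class $\phi$ has fixed points $\phi^\pm\in\UE$. In the Thurston compactification $\bar X=X\cup\PMF$, the maps $\phi^k$ converge to $\phi^+$ uniformly on compact subsets of $\bar X\setminus\{\phi^-\}$ as $k\to\infty$.
\end{enumerate}
\end{fact}

Item (2) is Kerckhoff's formula, since $|x|^2$ is comparable to the extremal length of $x$ at $o$. Item (3) holds because Thurston measure is $G$-invariant and is Lebesgue measure in charts. Applying (1) with $y=g^{-1}c_k$ shows that $g$ is $C\|g\|$-Lipschitz on $\MF$. Since $|gx|\gtrsim\|g\|^{-1}|x|$, it follows that
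\begin{equation}\label{eq:lip}
g^{\pm1}\text{ are $C\|g\|^2$-Lipschitz on }\PMF .
\end{equation}

\begin{lem}\label{lem:conv}
Let $f_n\in G$ satisfy $f_no\to\xi\in\UE$ and $f_n^{-1}o\to\eta\in\PMF$. Then $f_n\to\xi$ uniformly on compact subsets of $\{x\in\PMF:i(x,\eta)>0\}$, and $f_n^{-1}\to\eta$ uniformly on compact subsets of $\PMF\setminus\{\xi\}$.
\end{lem}

\begin{proof}
The maps $f_n^{\pm1}/\|f_n\|$ are uniformly Lipschitz on $\MF$. It suffices to treat a subsequence along which they converge locally uniformly to maps $A_\pm$. These maps are not identically zero, by Fact \ref{fact:basic}(2), and they satisfy
\begin{equation}\label{eq:adjoint}
i(A_+x,y)=i(x,A_-y).
\end{equation}
Let $\len$ be hyperbolic length at $o$, so that $\len(f_n^{-1}y)$ is the length of $y$ at $f_no$. By the definition of convergence in $\bar X$, the function $\len\circ A_-$ is a positive multiple of $i(\xi,\cdot)$ on curves, and hence on $\MF$. Likewise $\len\circ A_+$ is a positive multiple of $i(\eta,\cdot)$.

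In particular $A_-\xi=0$, so $i(A_+x,\xi)=0$ for all $x$. Since $\xi\in\UE$, we get $A_+x=c\,i(x,\eta)\,\xi$ for some $c>0$. Then \eqref{eq:adjoint} gives $A_-y=c\,i(\xi,y)\,\eta$. Both claims follow.
\end{proof}

\subsection{Random walks}\label{sub:rw}

The measure $\mu$ is \emph{non-elementary} if the semigroup generated by its support contains two pseudo-Anosov classes with disjoint fixed sets. The steps $(g_n)_{n\in\Z}$ are i.i.d.\ with law $\mu$, and $\omega_0=id$.

\begin{thm}[{\cite[Theorems 2.2.4 and 2.3.1]{KM96}, \cite{KV83}}]\label{thm:KM}
Almost surely $\omega_no$ converges in $\bar X$ to a point $\xi\in\UE$, and the law $\nu$ of $\xi$ has no atoms. If $\mu$ has finite first moment, then it has finite entropy and $(\PMF,\nu)$ is its Poisson boundary. In that case,
\[
\frac1n\log\frac{d\,\omega_n\nu}{d\nu}(\xi)\to h\qquad\text{almost surely.}
\]
\end{thm}

\subsection{Information and dimension}

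For a countably valued random variable $A$ and a $\sigma$-algebra $\cG$, the conditional information $I(A\mid\cG)$ is $-\log\Prob(A=a\mid\cG)$ evaluated at $a=A$. Its mean is $H(A\mid\cG)$, and it obeys the chain rule $I(A,B\mid\cG)=I(A\mid\cG)+I(B\mid\cG,A)$. From now on the parameter $t$ tends to infinity through the multiples of $\log2$.

\begin{lem}[cf.\ \cite{Bar85}]\label{lem:barron}
Let $A_t$ be countably valued random variables and let $\cG_t$ be $\sigma$-algebras. Each of the following holds almost surely.
\begin{enumerate}
\item If $q_t$ is a $\cG_t$-measurable probability vector, then $I(A_t\mid\cG_t)\le-\log q_t(A_t)+o(t)$.
\item If $\cG_t'\subseteq\cG_t$, then $I(A_t\mid\cG_t)\le I(A_t\mid\cG_t')+o(t)$.
\item If the law of $A_t$ given $\cG_t$ has $M_t<\infty$ atoms, then $I(A_t\mid\cG_t)\le\log M_t+o(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The variable $q_t(A_t)e^{I(A_t\mid\cG_t)}$ has mean at most $1$. By Markov's inequality and Borel--Cantelli, it is eventually at most $t^2$. This gives (1), of which (2) and (3) are special cases.
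\end{proof}

We use three standard facts about local dimensions of finite measures on Euclidean spaces, and hence on $\PMF$. They are preserved by bi-Lipschitz maps. At almost every point they can be computed with dyadic cubes in place of balls. Finally, if $m\ll m'$, then $m$ and $m'$ have the same local dimensions $m$-almost everywhere, by the Besicovitch differentiation theorem.

\section{Nesting and linearization}\label{sec:linear}

We fix a pseudo-Anosov class $\phi$ in the semigroup generated by the support of $\mu$.

\begin{lem}[Finite rank]\label{lem:rank}
There are compact neighborhoods $U$ of $\phi^+$ and $U^*$ of $\phi^-$ in $\PMF$ such that:
\begin{enumerate}
\item $i(x,y)\asymp1$ and $i(x,z)+i(y,z)\asymp|z|$ for all $x\in U$, $y\in U^*$ and $z\in\MF$;
\item the functions $i(x,\cdot)|_{U^*}$, $x\in U$, span a finite-dimensional vector space $V$.
\end{enumerate}
\end{lem}

\begin{proof}
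Item (1) holds for $(x,y)=(\phi^+,\phi^-)$. By continuity and compactness it holds on all sufficiently small neighborhoods.

For (2), fix a hyperbolic metric on $\Sigma$. Regard a measured foliation as a measured geodesic lamination, and thus as a $\pi_1\Sigma$-invariant Radon measure on the space of geodesics of $\mathbb H^2$. Let $\Delta$ be the space of ordered pairs of crossing geodesics modulo $\pi_1\Sigma$. It is the space of pairs of distinct tangent lines at a common point of $\Sigma$. The product $x\times y$ descends to a measure on $\Delta$ of total mass $i(x,y)$ \cite{Bon88}.

We claim that for small $U$ and $U^*$, the leaves of $x\in U$ and $y\in U^*$ cross at angles bounded away from zero. Otherwise there are $x_n\to\phi^+$ and $y_n\to\phi^-$ with crossing angles tending to $0$. Hausdorff limits of their supports are geodesic laminations that contain the supports of $\phi^+$ and $\phi^-$, respectively, and that share a leaf. This leaf crosses neither $\phi^+$ nor $\phi^-$. However, a geodesic that does not cross $\phi^+$ is asymptotic to a half-leaf of $\phi^+$. It therefore accumulates on the whole support of $\phi^+$ and crosses $\phi^-$. This proves the claim.

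Hence all the measures $x\times y$ are supported in one compact set $K\subseteq\Delta$. Call a \emph{box} a relatively compact open product set $A\times B$ of crossing pairs that embeds in $\Delta$. The intersection in $\Delta$ of two boxes is a finite disjoint union of boxes $(A\cap fA')\times(B\cap fB')$ with $f\in\pi_1\Sigma$. Cover $K$ with finitely many boxes and apply inclusion--exclusion. We obtain finitely many boxes $A_k\times B_k$ and signs, independent of $x$ and $y$, such that
\[
i(x,y)=\sum_k\pm\,x(A_k)\,y(B_k)\qquad(x\in U,\ y\in U^*).
\]
So $V$ lies in the span of the functions $y\mapsto y(B_k)$.
\end{proof}

Fix such $U$ and $U^*$; they are disjoint by (1). Fix also a compact neighborhood $U_0$ of $\phi^+$ contained in the interior of $U$.

\begin{definition}
The \emph{nesting semigroup} is $\cS=\{\gamma\in G:\gamma U\subseteq U_0\text{ and }\gamma^{-1}U^*\subseteq U^*\}$.
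\end{definition}

It is closed under products. It does not contain the identity, since $\PMF$ is connected and so $U\not\subseteq U_0$.

\begin{lem}\label{lem:enter}
There are open neighborhoods $O^\pm$ of $\phi^\pm$ in $\bar X$ such that $go\in O^+$ and $g^{-1}o\in O^-$ together imply $g\in\cS$.
\end{lem}

\begin{proof}
Otherwise there are $f_n\notin\cS$ with $f_n^{\pm1}o\to\phi^\pm$. By Lemma \ref{lem:conv}, $f_n\to\phi^+$ uniformly on $U$ and $f_n^{-1}\to\phi^-$ uniformly on $U^*$. Thus $f_n\in\cS$ for large $n$, a contradiction.
\end{proof}

We regard the elements of $V$ as homogeneous functions on the cone over $U^*$, and fix a Euclidean norm on $V$. For $x$ in the cone over $U$, let $\iota(x)=i(x,\cdot)\in V$. For $\gamma\in\cS$, the formula $(A_\gamma f)(y)=f(\gamma^{-1}y)$ makes sense and gives
\begin{equation}\label{eq:equivariant}
A_\gamma\,\iota(x)=\iota(\gamma x).
\end{equation}
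Hence $A_\gamma$ is a linear endomorphism of $V$, and $A_{\gamma\gamma'}=A_\gamma A_{\gamma'}$.

By Fact \ref{fact:basic}(4) there is $l$ such that all the curves $\phi^lc_k$ lie projectively in $U$ and all the curves $\phi^{-l}c_k$ lie projectively in $U^*$. Then
\[
\rho(x,x')\lesssim\rho(\phi^lx,\phi^lx')=\max_k|i(x,\phi^{-l}c_k)-i(x',\phi^{-l}c_k)|\lesssim\|\iota(x)-\iota(x')\|\lesssim\rho(x,x'),
\]
where the last step is Fact \ref{fact:basic}(1). So $\iota$ is bi-Lipschitz. For $\eta\in U^*$, define
\[
p_\eta(x)=\frac{\iota(x)}{i(x,\eta)},\qquad Z_\eta=\{f\in V:f(\eta)=0\}.
\]
The rescaling $x\mapsto x/i(x,\eta)$ on $U$ and its inverse $z\mapsto z/|z|$ are Lipschitz. Therefore the maps $p_\eta$ are uniformly bi-Lipschitz embeddings of $U$ into the affine hyperplanes $\{f(\eta)=1\}$, with uniformly bounded images. In particular, $x\mapsto[\iota(x)]$ is a bi-Lipschitz embedding of $U$ in $\mathrm P(V)$.

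\begin{lem}[Distortion and overlaps]\label{lem:distortion}
The following hold uniformly for $\gamma,\gamma'\in\cS$.
\begin{enumerate}
\item $|\gamma x|\asymp|\gamma^{-1}y|\asymp\|\gamma\|$ for all $x\in U$ and $y\in U^*$.
\item $\|\gamma\gamma'\|\asymp\|\gamma\|\|\gamma'\|$ and $\Leb(\gamma U)\asymp\|\gamma\|^{-D}$.
\item For every open $O\subseteq\PMF$ and every $N\ge1$,
\[
\frac1N\sum_{\gamma\in\cS,\ \gamma U\subseteq O}\|\gamma\|^{-D-1/N}\lesssim\Leb(O).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:rank}(1) gives $|\gamma x|\asymp i(\gamma x,y)=i(x,\gamma^{-1}y)\asymp|\gamma^{-1}y|$. As $x$ and $y$ are arbitrary, all these numbers are comparable to one another, and they are $\lesssim\|\gamma\|$. Conversely, for $z\in\MF$,
\[
|\gamma^{-1}z|\asymp\max_ki(\gamma^{-1}z,\phi^lc_k)\lesssim|z|\max_k|\gamma\phi^lc_k|\asymp|z|\,|\gamma x| .
\]
Thus $\|\gamma\|\lesssim|\gamma x|$, proving (1). Item (2) follows from (1) and Fact \ref{fact:basic}(3).

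For (3), fix $x\in\PMF$, $y\in U^*$ and an integer $R\ge0$. Suppose that $x\in\gamma U$ and $\log\|\gamma\|\in[R,R+1)$. Then $\gamma^{-1}x$ and $\gamma^{-1}y$ lie projectively in $U$ and $U^*$, and by (1) their norms are comparable to $e^{-R}$ and $e^R$. Applying Lemma \ref{lem:rank}(1) to this pair gives
\[
|\gamma^{-1}z|\asymp e^R\,i(x,z)+e^{-R}\,i(y,z)\qquad(z\in\MF).
\]
The right side does not depend on $\gamma$. So any two such elements satisfy $\|\gamma'^{-1}\gamma\|\lesssim1$. Since $G$ acts properly on $X$, their number is bounded independently of $x$ and $R$. By (2), the sum in (3) is at most a constant times
\[
\int_O\frac1N\sum_{\gamma\in\cS,\ x\in\gamma U}\|\gamma\|^{-1/N}\,d\Leb(x)\lesssim\Leb(O)\,\frac1N\sum_{R\ge0}e^{-R/N}\lesssim\Leb(O).\qedhere
\]
\end{proof}

\section{Renewal times}\label{sec:renewal}

\subsection{The construction}

Choose a power $\psi$ of $\phi$ such that $\psi^{\pm k}o\in O^\pm$ for all $k\ge1$. Replacing $\mu$ with a convolution power amounts to observing the walk along an arithmetic progression. This preserves $\nu$ and the first moment condition, and multiplies $h$ and $\lambda$ by the same factor. So in proving Theorems \ref{thm:exact}, \ref{thm:full} and \ref{thm:linear} we may and do assume that $\mu(\psi)>0$.

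\begin{definition}
A nonempty word $(a_1,\dots,a_n)$ in $G$ is \emph{ready} if $(a_k\cdots a_n)^{-1}o\in O^-$ for all $1\le k\le n$. For $n\in\Z$ we define two events:
\begin{itemize}
\item $R_n$: the word $(g_k,\dots,g_n)$ is ready for every $k\le n$;
\item $E_n$: whenever $k>n$ and $(g_{n+1},\dots,g_k)$ is ready, we have $g_{n+1}\cdots g_k\in\cS$.
\end{itemize}
\end{definition}

A nonempty suffix of a ready word is ready. The event $R_n$ depends on the steps up to time $n$, and $E_n$ depends on the steps after time $n$.

\begin{lem}\label{lem:positive}
The events $E_0$ and $R_0$ have positive probability.
\end{lem}

\begin{proof}
By Theorem \ref{thm:KM}, the closure of $\{\omega_no:n\ge0\}$ in $\bar X$ almost surely misses $\phi^-$. By Fact \ref{fact:basic}(4), there is $k$ such that with positive probability $\psi^k\omega_no\in O^+$ for all $n\ge0$. Prefixing $k$ steps equal to $\psi$, we see that with positive probability $\omega_no\in O^+$ for all $n\ge1$. This implies $E_0$ by Lemma \ref{lem:enter}. The same argument, applied to $\psi^{-1}$ and the walk $g_0^{-1}g_{-1}^{-1}\cdots$, handles $R_0$.
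\end{proof}

Let $\Prob'=\Prob(\,\cdot\mid E_0)$, with expectation $\E'$. We set $\tau_0=0$ and
\[
\tau_{k+1}=\min\{n>\tau_k:(g_{\tau_k+1},\dots,g_n)\text{ is ready and }E_n\text{ holds}\}.
\]
We write $\gamma_k=g_{\tau_{k-1}+1}\cdots g_{\tau_k}$ and $w_n=\gamma_1\cdots\gamma_n=\omega_{\tau_n}$.

\begin{prop}\label{prop:renewal}
Under $\Prob'$, the words $(g_{\tau_{k-1}+1},\dots,g_{\tau_k})$ are i.i.d., their products $\gamma_k$ lie in $\cS$, and $\kappa:=\E'\tau_1$ is finite. Almost surely $\diam(w_nU)\to0$ and $\bigcap_nw_nU=\{\xi\}$. If $\mu$ has finite first moment, then $\E'\log\|\gamma_1\|<\infty$.
\end{prop}

\begin{proof}
By the ergodic theorem, the times $n>0$ at which $R_n\cap E_n$ holds have density $\Prob(R_0)\Prob(E_0)>0$. Every such time is one of the $\tau_k$. Indeed, if $\tau_k<n$, then $(g_{\tau_k+1},\dots,g_n)$ is ready and so $\tau_{k+1}\le n$. Hence almost surely all $\tau_k$ are finite and $\tau_k=O(k)$. Also $\gamma_k\in\cS$, because $E_{\tau_{k-1}}$ holds and the word defining $\gamma_k$ is ready.

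We turn to independence. Suppose that $(g_1,\dots,g_n)$ is ready and $E_n$ holds, and let $0\le j<n$. We claim that $E_j$ holds as soon as its defining condition holds for all $k\in(j,n]$. In that case $g_{j+1}\cdots g_n\in\cS$, since this word is ready. If $k>n$ and $(g_{j+1},\dots,g_k)$ is ready, then so is its suffix $(g_{n+1},\dots,g_k)$, whose product lies in $\cS$ by $E_n$. Thus $g_{j+1}\cdots g_k\in\cS$, as claimed.

It follows that $E_0\cap\{\tau_1=n\}=B_n\cap E_n$ for an event $B_n$ that depends only on $g_1,\dots,g_n$. Therefore, under $\Prob'$, the steps after time $\tau_1$ are independent of $(g_1,\dots,g_{\tau_1})$ and have the same law as $(g_k)_{k\ge1}$. By induction the words are i.i.d. Since $\tau_k=O(k)$, the strong law of large numbers forces $\kappa<\infty$. If $\mu$ has finite first moment, then $\sum_{j\le k}\log\|\gamma_j\|\le\sum_{n\le\tau_k}d(o,g_no)=O(k)$, and the same reasoning gives $\E'\log\|\gamma_1\|<\infty$.

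Finally, $w_no\to\xi\in\UE$. Consider a subsequence along which $w_n^{-1}o$ converges to some $\eta\in\PMF$. Since $w_n^{-1}U^*\subseteq U^*$, Lemma \ref{lem:conv} shows that $\eta\in U^*$. So $i(\cdot,\eta)>0$ on $U$, and the same lemma shows that $w_n\to\xi$ uniformly on $U$. The compact sets $w_nU$ are nested, so they decrease to $\{\xi\}$.
\end{proof}

Together with \eqref{eq:equivariant} and the bi-Lipschitz embedding of Section \ref{sec:linear}, this proves Theorem \ref{thm:linear} with $E=E_0$.

\subsection{Entropy and escape rate of the renewal walk}

From now on, $\mu$ has finite first moment. Let $\hat\mu$ and $m$ be the laws of $\gamma_1$ and $\xi$ under $\Prob'$. Then $m$ is carried by $U_0$, and the law of $\xi$ given $\gamma_1,\dots,\gamma_n$ is $w_nm$. Put $\hat h=\kappa h$ and $\hat\lambda=\kappa\lambda$.

\begin{lem}\label{lem:transfer}
The following hold under $\Prob'$.
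\begin{enumerate}
\item If $m$ is exact dimensional, then so is $\nu$, with the same dimension. If $m\ll\Leb$, then $\nu\ll\Leb$.
\item $\frac1n\log\|w_n\|\to\hat\lambda$ almost surely, and $\E'\log\|w_n\|\le n\hat\lambda+C$ for all $n$.
\item $H(\gamma_1)<\infty$ and $H(\gamma_1)-H(\gamma_1\mid\xi)=\hat h$. Moreover $\E'\log\frac{d\,w_nm}{dm}(\xi)=n\hat h$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $E_n$ depends only on the steps after time $n$,
\[
\Prob(\{\xi\in A\}\cap E_n)=\Prob(E_0)\sum_g\mu^{*n}(g)\,gm(A).
\]
Almost surely some $E_n$ with $n\ge0$ holds. So $\nu$ is equivalent to a countable convex combination of translates of $m$, and $m\ll\nu$. As $G$ acts by bi-Lipschitz maps, (1) follows.

The limit in (2) follows from $\tau_n/n\to\kappa$ and Kingman's theorem, which also gives convergence of the means. By Lemma \ref{lem:distortion}(2), the sequence $\E'\log\|w_n\|-C$ is superadditive for some $C$. This gives the bound.

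By Lemma \ref{lem:distortion}(3), $\sum_{\cS}\|\gamma\|^{-D-1}<\infty$. Since $\E'\log\|\gamma_1\|<\infty$, Gibbs' inequality gives $H(\gamma_1)<\infty$. By Bayes' rule, $\log\frac{d\gamma_1m}{dm}(\xi)$ is integrable with mean $h':=H(\gamma_1)-H(\gamma_1\mid\xi)$. Its Birkhoff sums are $\log\frac{d\,w_nm}{dm}(\xi)$, which therefore have mean $nh'$ and grow almost surely at rate $h'$. On the other hand, with $f=dm/d\nu$,
\[
\log\frac{d\,w_nm}{dm}(\xi)=\log\frac{d\,\omega_{\tau_n}\nu}{d\nu}(\xi)+\log f(w_n^{-1}\xi)-\log f(\xi).
\]
The last two terms are finite and their laws do not depend on $n$, so they are $o(n)$ in probability. Theorem \ref{thm:KM} now gives $h'=\kappa h$.
\end{proof}

\section{Exact dimensionality}\label{sec:exact}

\subsection{The linear cocycle}

The maps $\gamma^{-1}$, $\gamma\in\cS$, act continuously on the compact set $U^*$. Choose an extremal stationary measure for the Markov chain on $U^*$ that applies $\gamma^{-1}$ with probability $\hat\mu(\gamma)$. It yields a stationary ergodic process $(\gamma_k,\eta_k)_{k\in\Z}$ with
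\[
\eta_k=\gamma_k^{-1}\eta_{k-1}/|\gamma_k^{-1}\eta_{k-1}|\in U^*,
\]
in which $\gamma_1,\gamma_2,\dots$ are i.i.d.\ with law $\hat\mu$ and independent of the \emph{past} $\cP=\sigma(\gamma_k,\eta_k:k\le0)$. In the rest of the paper $\Prob$ and $\E$ refer to this process, and $T$ is its shift. We keep the notation $w_n$ and $\{\xi\}=\bigcap w_nU$, and we write $\Gamma_n$ for the word $(\gamma_1,\dots,\gamma_n)$.

Put $L=A_{\gamma_1}/|\gamma_1^{-1}\eta_0|$ and $L_n=L\,(L\circ T)\cdots(L\circ T^{n-1})$. Then $(L_nf)(\eta_0)=f(\eta_n)$, so $L_n$ maps $Z_{\eta_n}$ into $Z_{\eta_0}$. By \eqref{eq:equivariant},
\begin{equation}\label{eq:affine}
L_n\,p_{\eta_n}(x)=p_{\eta_0}(w_nx)\qquad(x\in U).
\end{equation}
Thus the walk is affine in the charts $p_\eta$.

Choose $x_0,x_1,\dots\in U$ whose images under $\iota$ form a basis of $V$. The vectors $p_\eta(x_k)-p_\eta(x_0)$, $k\ge1$, form a basis of $Z_\eta$ that varies continuously with $\eta\in U^*$. So \eqref{eq:affine} gives $\|L_n|_{Z_{\eta_n}}\|\lesssim\diam(w_nU)$. These norms are bounded and tend to $0$ almost surely. By Fatou's lemma $\E\log\|L_n|_{Z_{\eta_n}}\|<0$ for large $n$, and by subadditivity the top exponent on $Z$ is negative.

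We apply the one-sided Oseledets theorem over $T^{-1}$, which allows singular matrices (see \cite{Arn98}). Almost surely the rate
\[
\chi(v)=-\lim_n\frac1n\log\|(L_n\circ T^{-n})v\|
\]
exists for every $v\in Z_{\eta_0}$ and belongs to a deterministic finite subset of $(0,\infty]$. Let $\chi_1<\dots<\chi_s$ be those rates that are at most $2\hat\lambda$. Define
\[
F_0=Z_{\eta_0},\qquad F_j=\{v\in Z_{\eta_0}:\chi(v)>\chi_j\}\quad(1\le j\le s).
\]
In particular $F_s=\{\chi>2\hat\lambda\}$. These subspaces are $\cP$-measurable and have constant dimensions, and $F_j\circ T$ is the preimage of $F_j$ under $L$. So $L$ induces isomorphisms $V/(F_j\circ T)\to V/F_j$.

The spectrum of a block triangular cocycle is the union of the spectra of its diagonal blocks. Hence the invertible cocycle induced on $F_0/F_s$ has the finite exponents $-\chi_1,\dots,-\chi_s$. It is bounded, so the logarithm of its determinant is integrable, and then so is the logarithm of the norm of its inverse. The two-sided Oseledets theorem now gives an equivariant splitting $F_0/F_s=W_1\oplus\dots\oplus W_s$ with $F_j/F_s=\bigoplus_{k>j}W_k$ such that, almost surely:
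\begin{itemize}
\item[(O1)] $\|L_nv\|=e^{-\chi_jn+o(n)}\|v\|$ uniformly over $v\in W_j\circ T^n$, in the quotient norms;
\item[(O2)] the projections onto the summands $W_j\circ T^n$ have norm $e^{o(n)}$.
\end{itemize}

Let $\Pi_j$ be the orthogonal projection of $V$ with kernel $F_j$, and identify its image with $V/F_j$. Discarding $F_s$ loses nothing:

\begin{lem}\label{lem:bilip}
Almost surely $\Pi_s\circ p_{\eta_0}$ is bi-Lipschitz on $U$. In particular $s\ge1$ and $\lambda>0$.
\end{lem}

\begin{proof}
Let $B_n$ be the restriction of $L_n\circ T^{-n}$ to $F_0$, and let $v=p_{\eta_0}(x)-p_{\eta_0}(x')$ with $x,x'\in U$. By \eqref{eq:affine} and \eqref{eq:lip}, $\|B_nv\|\ge a_n\|v\|$, where
\[
a_n=c\,\|\gamma_{-n+1}\cdots\gamma_0\|^{-2}=e^{-2\hat\lambda n+o(n)}.
\]
By the definition of $F_s$, there is a random $n$ with $\|B_n|_{F_s}\|\le a_n/2$. Splitting $v$ into $v-\Pi_sv\in F_s$ and $\Pi_sv$ gives $\frac12a_n\|v\|\le\|B_n\|\,\|\Pi_sv\|$.
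\end{proof}

For $0\le j\le s$, we define
\[
Y_j=\Pi_j\,p_{\eta_0}(\xi),\qquad\cQ_j=\cP\vee\sigma(Y_j),\qquad H_j=H(\gamma_1\mid\cQ_j).
\]
Then $\cP=\cQ_0\subseteq\dots\subseteq\cQ_s=\cP\vee\sigma(\xi)$, where the last equality is Lemma \ref{lem:bilip}. Since $\cP$ is independent of $(\gamma_1,\xi)$, Lemma \ref{lem:transfer}(3) yields
\begin{equation}\label{eq:total}
H(\gamma_1)=H_0\ge H_1\ge\dots\ge H_s=H_0-\hat h.
\end{equation}

\subsection{Two estimates of information}

Fix a system of dyadic cubes in $V$. After a generic translation, almost surely no $Y_j$ lies on the boundary of a cube. Let $Y_j^t$ be the cube of side $e^{-t}$ containing $Y_j$, and set
\[
\cQ_j^t=\cP\vee\sigma(Y_1^t,\dots,Y_j^t)\subseteq\cQ_j,\qquad\cQ_0^t=\cP .
\]
The first estimate says that, for guessing $\Gamma_n$, knowing $Y_j$ up to $e^{-\chi_jn}$ is as good as knowing it exactly. We use the convention $\chi_0=0$.

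\begin{lem}\label{lem:guess}
Let $0\le j\le s$, let $\theta>0$ satisfy $\theta\chi_j\le1$, and put $n=\lfloor\theta t\rfloor$. Then almost surely
\[
I(\Gamma_n\mid\cQ_j^t)=nH_j+o(t).
\]
\end{lem}

\begin{proof}
By \eqref{eq:affine}, $Y_j$ is the image of $Y_j\circ T^k$ under the isomorphism $\bar L_k:V/(F_j\circ T^k)\to V/F_j$ induced by $L_k$. This isomorphism is determined by $\cP$ and $\Gamma_k$. Hence $\cQ_j\vee\sigma(\Gamma_k)=T^{-k}\cQ_j$. The chain rule and the ergodic theorem give
\[
I(\Gamma_n\mid\cQ_j)=\sum_{k<n}I(\gamma_1\mid\cQ_j)\circ T^k=nH_j+o(t).
\]
This settles the case $j=0$. By Lemma \ref{lem:barron}(2), it also gives the lower bound for every $j$.

For the upper bound, let $j\ge1$ and $0<\epsilon<1/2$. By martingale convergence there is a scale $u$ with $H(\gamma_1\mid\cP,Y_j^u)\le H_j+\epsilon$. For a past $\pi$, a point $y\in V$ and a letter $a$, put
\[
q(a\mid\pi,y)=(1-\epsilon)\,\Prob\big(\gamma_1=a\mid\text{the past is }\pi,\ y\in Y_j^u\big)+\epsilon\,\hat\mu(a).
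\]
Here the conditional probability is read as $\hat\mu(a)$ if the cube of $y$ has probability zero given $\pi$. For the actual past $\pi$, define
\[
c_r=\sup_{\|y-Y_j\|\le r}-\log q(\gamma_1\mid\pi,y),\qquad c_*=-\log\big(\epsilon\,\hat\mu(\gamma_1)\big).
\]
Then $0\le c_r\le c_*$ and $\E c_*=H_0+\log(1/\epsilon)$. Since $Y_j$ is interior to its cube, $c_r\to-\log q(\gamma_1\mid\pi,Y_j)$ as $r\to0$. By dominated convergence we can fix $r>0$ with $\E c_r\le H_j+3\epsilon$.

We now guess the letters one at a time. Let $y_0=\E[Y_j\mid\cQ_j^t]$. Then $y_0-Y_j$ lies in $F_0/F_j$ and has norm $\lesssim e^{-t}$. Given letters $a_1,\dots,a_k$ in the support of $\hat\mu$, let $\pi_k$ be the past obtained by appending them to $\pi$. Let $y_k$ be the preimage of $y_0$ under the isomorphism $\bar L_k$ that they determine. Then
\[
q_t(a_1,\dots,a_n)=\prod_{k<n}q(a_{k+1}\mid\pi_k,y_k)
\]
is a $\cQ_j^t$-measurable probability vector. Along the true word $\Gamma_n$, (O1) gives
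\[
\|y_k-Y_j\circ T^k\|=\|\bar L_k^{-1}(y_0-Y_j)\|\le e^{\chi_jk-t+o(t)}
\]
uniformly in $k\le n$. Since $\chi_jn\le t$, for large $t$ this is less than $r$ whenever $k\le(1-\epsilon)n$. By the ergodic theorem,
\begin{align*}
-\log q_t(\Gamma_n)&\le\sum_{k<n}c_r\circ T^k+\sum_{(1-\epsilon)n<k<n}c_*\circ T^k\\
&\le n\big(H_j+3\epsilon+\epsilon H_0+\epsilon\log(1/\epsilon)\big)+o(t).
\end{align*}
We apply Lemma \ref{lem:barron}(1) and let $\epsilon\to0$ along a sequence.
\end{proof}

The second estimate says that the word and $Y_{j-1}$ together locate $Y_j$.

\begin{lem}\label{lem:locate}
Let $1\le j\le s$ and $n=\lfloor t/\chi_j\rfloor$. Then $I(Y_j^t\mid\cQ_{j-1}^t,\Gamma_n)=o(t)$ almost surely.
\end{lem}

\begin{proof}
Given $\cQ_{j-1}^t$ and $\Gamma_n$, equation \eqref{eq:affine} confines $Y_j$ to a set of diameter at most
\[
r_t=\sup\big\{\|\Pi_jL_nv\|:v\in Z_{\eta_n},\ \|v\|\le C,\ \|\Pi_{j-1}L_nv\|\le Ce^{-t}\big\}
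\]
for a suitable constant $C$. The number $r_t$ depends only on $\cP$ and $\Gamma_n$. So the conditional law of $Y_j^t$ has $\lesssim(1+e^tr_t)^{\dim V}$ atoms. By Lemma \ref{lem:barron}(3), it is enough to show that $r_t\le e^{-t+o(t)}$ almost surely.

Take $v$ as in the supremum. Write its class modulo $F_s\circ T^n$ as $\sum_kv_k$ with $v_k\in W_k\circ T^n$. By (O2), $\|v_k\|\le e^{o(t)}$. The map $\Pi_{j-1}$ kills $W_k$ for $k\ge j$ and is injective on $\bigoplus_{k<j}W_k$. Hence $\|\sum_{k<j}L_nv_k\|\le C'e^{-t}$, with a random $C'$ that does not depend on $t$ or $v$. By (O1), $\|L_nv_j\|\le e^{-\chi_jn+o(t)}=e^{-t+o(t)}$. Finally, $\Pi_j$ kills $L_nv_k$ for $k>j$.
\end{proof}

\subsection{The dimension formula}

\begin{thm}[Ledrappier--Young formula]\label{thm:LY}
The measures $m$ and $\nu$ are exact dimensional, and
\[
\dim\nu=\sum_{j=1}^s\delta_j,\qquad\text{where }\ \delta_j=\frac{H_{j-1}-H_j}{\chi_j}.
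\]
Moreover, $0\le\delta_j\le\dim(F_{j-1}/F_j)$ and $\sum_j\delta_j\chi_j=\hat h$.
\end{thm}

\begin{proof}
Fix $j\ge1$ and let $n=\lfloor t/\chi_j\rfloor$. Expanding $I(Y_j^t,\Gamma_n\mid\cQ_{j-1}^t)$ in two ways gives
\[
I(Y_j^t\mid\cQ_{j-1}^t)=I(\Gamma_n\mid\cQ_{j-1}^t)-I(\Gamma_n\mid\cQ_j^t)+I(Y_j^t\mid\cQ_{j-1}^t,\Gamma_n).
\]
Lemma \ref{lem:guess} applies to the first two terms on the right and Lemma \ref{lem:locate} to the third. So the left side is $\delta_jt+o(t)$ almost surely. Summing over $j$, we obtain
\begin{equation}\label{eq:sum}
I(Y_1^t,\dots,Y_s^t\mid\cP)=\delta t+o(t),\qquad\delta:=\sum_j\delta_j .
\end{equation}
Given $\cP$ and $Y_s^t$, each $Y_j^t$ takes boundedly many values, because $Y_j=\Pi_jY_s$. By the chain rule and Lemma \ref{lem:barron}(3), $I(Y_s^t\mid\cP)=\delta t+o(t)$ as well.

The law of $Y_s$ given $\cP$ is the image of $m$ under $\Pi_s\circ p_{\eta_0}$. We have shown that for almost every past this image is exact dimensional with dimension $\delta$. By Lemma \ref{lem:bilip} the same holds for $m$, and by Lemma \ref{lem:transfer}(1) for $\nu$.

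Given $\cQ_{j-1}^t$, the cube $Y_j^t$ takes $\lesssim e^{t\dim(F_{j-1}/F_j)}$ values. This gives the upper bound on $\delta_j$. The remaining claims follow from \eqref{eq:total}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Only the two bounds remain. Since $\chi_j\le2\hat\lambda$, we have $\delta\ge\hat h/2\hat\lambda=h/2\lambda$.

For the upper bound, let $0<\theta<1/(2\hat\lambda)$ and $n=\lfloor\theta t\rfloor$. Almost surely $\|w_n\|^2e^{-t}\to0$. By \eqref{eq:lip}, the $e^{-t}$-neighborhood of $w_nU_0$ is then eventually contained in $w_nU$. By Fact \ref{fact:basic}(3) and Lemma \ref{lem:distortion}(2), the set $w_nU_0$ is covered by $\lesssim\|w_n\|^{-D}e^{(D-1)t}$ balls of radius $e^{-t}$. Since $\xi\in w_nU_0$, Lemma \ref{lem:barron}(3) gives
\[
I(Y_1^t,\dots,Y_s^t\mid\cP,\Gamma_n)\le(D-1)t-D\hat\lambda n+o(t).
\]
By the chain rule, the left side of \eqref{eq:sum} exceeds this information by $I(\Gamma_n\mid\cP)-I(\Gamma_n\mid\cQ_s^t)$. That difference is $n\hat h+o(t)$ by Lemma \ref{lem:guess}. Hence $\delta\le D-1-\theta(D\hat\lambda-\hat h)$. Letting $\theta\to1/(2\hat\lambda)$, we conclude that
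\begin{equation}\label{eq:upper}
\dim\nu\le D-1-\frac{D\lambda-h}{2\lambda}=\frac h{2\lambda}+3\mathsf g-4.\qedhere
\end{equation}
\end{proof}

\begin{remark}\label{rem:principal}
Suppose that $\phi$ has only three-pronged singularities, as can be arranged when the support of $\mu$ generates $G$ as a semigroup. Then $U$ and $U^*$ can be taken in the charts of a complete train track and its dual, where $i$ is a nondegenerate bilinear form \cite[Section 3.4]{PH92}. In this case $V\cong\R^D$ and $A_\gamma$ is the matrix of $\gamma$ in the chart. The $\chi_j$ are then the gaps between the top Lyapunov exponent of these matrices and the other exponents. We do not use this identification.
\end{remark}

\section{Absolute continuity}\label{sec:ac}

\begin{prop}\label{prop:ac}
We have $\hat h\le D\hat\lambda$. If equality holds, then $m\ll\Leb$.
\end{prop}

\begin{proof}
Fix $N\ge1$. Let $\mathbf n$ be uniform on $\{N+1,\dots,2N\}$ and independent of the process. Put $w=w_{\mathbf n}$ and let $p$ be its law on $\cS$. The constants below do not depend on $N$.

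We first bound the entropy of $w$ from below. Given $w$, the point $\xi$ has law $wm$. So Lemma \ref{lem:transfer}(3) gives
\[
H(w)-H(w\mid\xi)=\E\log\frac{d\,wm}{dm}(\xi)=\hat h\,\E\mathbf n .
\]
The elements $w_1,w_2,\dots$ are distinct, because $\cS$ is a semigroup that does not contain the identity. As $\xi$ is a function of $(\gamma_k)_{k\ge1}$, we have $H(w\mid\xi)\ge H(w\mid\gamma_1,\gamma_2,\dots)=\log N$. Therefore
\begin{equation}\label{eq:entropy}
H(w)\ge\hat h\,\E\mathbf n+\log N .
\end{equation}

We compare $p$ with the weights $q(\gamma)=N^{-1}\|\gamma\|^{-D-1/N}$ on $\cS$. By \eqref{eq:entropy}, Lemma \ref{lem:transfer}(2) and $\E\mathbf n\le2N$,
\[
\E\log\frac{p(w)}{q(w)}=-H(w)+\log N+\Big(D+\frac1N\Big)\E\log\|w\|\le(D\hat\lambda-\hat h)\,\E\mathbf n+C.
\]
The negative part of $\log(p/q)$ is at most $q/p$. The mean of $q(w)/p(w)$ is at most $\sum_\cS q$, which is bounded by Lemma \ref{lem:distortion}(3). Hence
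\begin{equation}\label{eq:KL}
0\le\E\log^+\frac{p(w)}{q(w)}\le(D\hat\lambda-\hat h)\,\E\mathbf n+C'.
\end{equation}
Letting $N\to\infty$ proves that $\hat h\le D\hat\lambda$.

Suppose now that equality holds. Let $A\subseteq\PMF$ be compact with $\Leb(A)=0$, let $O\supseteq A$ be open, and let $K>1$. Choose $r>0$ so that $O$ contains the $r$-neighborhood of $A$. If $\xi\in A$ and $\diam(wU)<r$, then $wU\subseteq O$. Thus
\[
m(A)\le\Prob\big(\diam(wU)\ge r\big)+\Prob\big(p(w)>Kq(w)\big)+K\sum_{\gamma\in\cS,\ \gamma U\subseteq O}q(\gamma).
\]
The first term tends to $0$ as $N\to\infty$, by Proposition \ref{prop:renewal}. The second is at most $C'/\log K$ by \eqref{eq:KL}. The third is $\lesssim K\Leb(O)$ by Lemma \ref{lem:distortion}(3). We let $N\to\infty$, then $\Leb(O)\to0$, and then $K\to\infty$. This gives $m(A)=0$, and inner regularity yields $m\ll\Leb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
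Proposition \ref{prop:ac} gives $h\le D\lambda$. Together with \eqref{eq:upper}, this shows that (1) implies (2). By Proposition \ref{prop:ac} and Lemma \ref{lem:transfer}(1), (2) implies (3). Clearly (3) implies (4). If (4) holds, some nonzero measure is absolutely continuous with respect to both $\nu$ and $\Leb$. Its local dimension is almost everywhere equal both to $\dim\nu$ and to $D-1$, so (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:drop}]
The orbit map from a word metric to $X$ is Lipschitz, so in both cases $\mu$ has finite first moment. The harmonic measure of a finitely supported non-elementary measure is singular by the main theorem of \cite{Gad14}. By \cite{GMT17}, the same is true for a measure with finite first moment in a word metric whose support generates a non-elementary subgroup as a semigroup. Thus (4) of Theorem \ref{thm:full} fails, and so do (1) and (2). The set of points at which $\nu$ has local dimension $\dim\nu$ has full measure, and its Hausdorff dimension is $\dim\nu<6\mathsf g-7$.
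\end{proof}

\section{Discussion \& Further questions}

Theorem \ref{thm:LY} expresses the dimension through the way the entropy is shared among the contraction rates, but it does not determine the shares. Its constraints $0\le\delta_j\le\dim(F_{j-1}/F_j)$ and $\sum\delta_j\chi_j=\hat h$ bound $\dim\nu$ by the \emph{Lyapunov dimension}, which is obtained by filling the slowest directions first. We expect equality when the support of $\mu$ generates $G$ as a semigroup, with the rates of Remark \ref{rem:principal}. We have not proved this. It appears to require a projection theorem of the kind behind \cite{HS17}, in higher dimensions.

The first moment enters through the Oseledets theorem and the finiteness of $h$ and $\lambda$. Since Theorem \ref{thm:linear} needs no moment, one may ask whether $\nu$ is exact dimensional for every non-elementary measure of finite entropy.

Finally, the linearization uses little beyond an invariant pairing of locally finite rank and the convergence property of Lemma \ref{lem:conv}. For outer automorphism groups of free groups there is a similar pairing between trees and currents. It would be interesting to know whether it leads to a dimension theory for harmonic measures on the boundary of Outer space.

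\end{document}
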